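\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Aut}{{\rm Aut}}

\title{A Torelli theorem for the Chow ring of abelian and irregular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two complex abelian varieties of dimension $\geq 2$ have isomorphic rational Chow rings if and only if they are isogenous up to an automorphism of the field $\C$. The relations $D_1^2+\ldots+D_m^2=0$ between divisors homologous to zero already determine both the field and the isogeny class. More generally, for any smooth projective variety of Albanese dimension $\geq 2$, an abstract isomorphism of Chow rings acts on these divisors as a unique field automorphism followed by a quasi-isogeny. In particular, the Grothendieck ring of vector bundles on such a variety determines its Picard variety up to isogeny and conjugation.
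\end{abstract}

\section{Introduction}

Chow groups are taken with rational coefficients, unless otherwise stated. By the work of Bloch \cite{bloch} and Beauville \cite{beauville1}, \cite{beauville}, the Chow ring $\CH^*(A)$ of a complex abelian variety has a rich formal structure. This structure is common to all abelian varieties, and one may ask what the ring remembers about $A$ itself. The group $\CH^1(A)_{\rm hom}=\Pic^0(A)\otimes\Q$ remembers nothing, since it is a $\Q$-vector space of dimension $2^{\aleph_0}$ for every $A\neq0$. The first object to consider is thus the product
\begin{equation}\label{eqproduct}
{\rm Sym}^2\,\CH^1(A)_{\rm hom}\rightarrow \CH^2(A).
\end{equation}
Voisin studied the shortest relation that can hold for this product, namely $D^2=0$. For a very general $A$, she proved that it has only countably many solutions when $\dim A\geq3$ \cite{voisinchowab}, and no nonzero solution when $\dim A\geq 4$ \cite[Theorem 1.2]{voisinpirola}. By contrast, the longer relations
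$$D_1^2+\ldots+D_m^2=0\quad{\rm in}\ \CH^2(A)$$
always have many solutions, coming from linear systems on curves in $\Pic^0(A)$ (see (\ref{eqsquares}) below). The purpose of this paper is to show that they determine $A$, to the extent that this is possible.

Two operations leave the Chow ring unchanged. One is isogeny. The other is conjugation: if $X$ is a smooth complex variety and $\sigma\in\Aut(\C)$ is a field automorphism, the conjugate variety $X^\sigma$ is isomorphic to $X$ as a scheme, whence a ring isomorphism $\sigma_*:\CH^*(X)\rightarrow\CH^*(X^\sigma)$. Our first theorem says that there are no others. A \emph{quasi-isogeny} is an invertible homomorphism of abelian varieties with $\Q$-coefficients.

\begin{theo}\label{theoabelian}
Let $A$ and $B$ be complex abelian varieties, with $\dim A\geq2$. The following are equivalent.

(i) The rings $\CH^*(A)$ and $\CH^*(B)$ are isomorphic.

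(ii) There is a group isomorphism $\psi:\CH^1(A)_{\rm hom}\rightarrow\CH^1(B)_{\rm hom}$ such that, for all $m$ and all $D_1,\ldots,D_m\in\CH^1(A)_{\rm hom}$,
$$\sum_i D_i^2=0\ \ {\rm in}\ \CH^2(A)\quad\Longleftrightarrow\quad\sum_i\psi(D_i)^2=0\ \ {\rm in}\ \CH^2(B).$$

(iii) $B$ is isogenous to $A^\sigma$ for some $\sigma\in\Aut(\C)$.

\noindent Furthermore, any $\psi$ as in (ii) is equal to $u\circ\sigma_*$ for a unique $\sigma\in\Aut(\C)$ and a unique quasi-isogeny $u:\Pic^0(A^\sigma)\rightarrow\Pic^0(B)$.
\end{theo}

There is no genericity assumption on $A$, and the isomorphisms are not assumed to be continuous or induced by correspondences. The group structure of $A$ turns out to play no role either. Recall that a smooth projective variety has Albanese dimension $\geq2$ if and only if it carries two holomorphic $1$-forms whose wedge product is nonzero.

\begin{theo}\label{theogeneral}
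Let $X$ and $Y$ be smooth connected complex projective varieties, with $X$ of Albanese dimension $\geq2$. Let $\Psi:\CH^*(X)\rightarrow\CH^*(Y)$ be a ring isomorphism, not necessarily graded. Then $\Psi$ maps $\CH^{\geq i}(X)$ onto $\CH^{\geq i}(Y)$ for $i=1,2$, hence induces an isomorphism $\psi:\CH^1(X)\rightarrow\CH^1(Y)$. There exist a unique $\sigma\in\Aut(\C)$ and a unique quasi-isogeny $u:\Pic^0(X^\sigma)\rightarrow\Pic^0(Y)$ such that
$$\psi=u\circ\sigma_*\quad{\rm on}\ \CH^1(X)_{\rm hom}.$$
\end{theo}

The Chern character identifies the rings $K_0(X)\otimes\Q$ and $\CH^*(X)$. As gradings are ignored in Theorem \ref{theogeneral}, we get

\begin{coro}\label{coroK}
Let $X$ and $Y$ be as above. If the Grothendieck rings of vector bundles $K_0(X)$ and $K_0(Y)$ are isomorphic, then $\Pic^0(Y)$ is isogenous to a conjugate of $\Pic^0(X)$. If moreover $X$ has a model over $\Q$, then $\Pic^0(Y)$ is isogenous to $\Pic^0(X)$.
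\end{coro}

For comparison, the derived category of $X$ determines $\Pic^0(X)$ up to isogeny \cite{popaschnell}, and together with its tensor product it determines $X$ \cite{balmer}. In Corollary \ref{coroK} only the Grothendieck ring is given.

\begin{rema}
The assumption on the Albanese dimension cannot be dropped, since all curves of positive genus have isomorphic Chow rings. Isogeny cannot be replaced by isomorphism in the conclusion, even if one starts from a graded isomorphism of integral Chow rings (see Proposition \ref{propintegral}).
\end{rema}

\begin{rema}
When $A$ is defined over $\overline{\Q}$, the Bloch--Beilinson conjectures predict that (\ref{eqproduct}) vanishes on the divisors defined over $\overline\Q$. The isogeny class of $A$ should thus be invisible in their products. Theorem \ref{theoabelian} shows that it is visible in the products of transcendental divisors.
\end{rema}

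\begin{rema}
Theorem \ref{theogeneral} describes $\Psi$ only on divisors homologous to zero, and gives no information when $b_1(X)=0$. We do not know, for example, whether the ring $\CH^*(S\times S)$ determines the transcendental motive of a K3 surface $S$ up to conjugation. For isomorphisms induced by correspondences, Torelli theorems for K3 surfaces are proved in \cite{fuvial}.
\end{rema}

The closest earlier results concern Milnor $K$-theory. The product (\ref{eqproduct}) is an abelian analogue of the symbol $K^*\times K^*\rightarrow K_2(K)$ (see \cite{somekawa}). Bogomolov and Tschinkel \cite{bogomolovtschinkel} and Cadoret and Pirutka \cite{cadoretpirutka} recovered function fields from their symbols, and Topaz \cite{topaz} did so for all fields of large enough transcendence degree, including $\C$. Their arguments start from the Steinberg relation $\{x,1-x\}=0$. We have no relation of such a short and explicit form at our disposal, and Voisin's theorem shows that the shortest candidates need not exist. In another direction, Zilber \cite{zilber} recovered a curve from the abstract group of points of its Jacobian, given the subset formed by the points of the curve. In our situation no such subset is given.

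\subsection{Strategy of the proofs}
As in \cite{topaz}, we first show that the isomorphism respects algebraic dependence. A theorem of Evans and Hrushovski \cite{evanshrushovski} then provides the automorphism $\sigma$. The main point is thus to recognize, from the ring structure alone, the divisors which are defined over an extension of transcendence degree $1$ of a given subfield $L\subset\C$.

For this we use the \emph{length} of a sum of products of divisors, that is, the smallest number of products needed to write it. Products of divisors parameterized by a curve define a homomorphism from the Jacobian of the curve, and its image is a group whose elements have bounded length. Conversely, the argument of Mumford \cite{mumford} and Roitman \cite{roitman1} shows that a cycle has zero infinitesimal invariant over $L$ if the sums of its conjugates under $\Aut(\C/L)$ have bounded length. The difficulty is that an abstract isomorphism has no reason to be compatible with the actions of $\Aut(\C/L)$ on the two sides. We overcome it in Proposition \ref{propbounded}, by constructing a set of cycles of bounded length which is stable under translation by the Jacobian, and whose definition involves only the ring structure and divisors defined over $L$. Its image is then stable under the automorphisms acting on the other side.

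The infinitesimal invariant of a product is the product of the infinitesimal invariants, so that, as in \cite{voisinpirola}, we are led to a quadratic equation which forces these invariants to have rank $1$ in a suitable sense. It is solved in Proposition \ref{proprankone} with the help of the Castelnuovo--de Franchis theorem. Once $\sigma$ has been constructed, we show in Section \ref{secproofs} that $\psi$ differs from a quasi-isogeny by a homomorphism with countable image, and that this homomorphism vanishes.

The last section contains two examples. One of them shows that the equation $D^2=0$ has nonzero solutions on a very general abelian threefold, which is the dimension left open in \cite[Section 3.3]{voisinpirola}.

\section{Products of divisors and their infinitesimal invariants}\label{secreview}

Varieties denoted by $X$ or $Y$ are smooth, connected and projective over $\C$. We write $J_X:=\Pic^0(X)$, so that $\CH^1(X)_{\rm hom}=J_X(\C)_\Q$, and we use the same letter for a point of $J_X(\C)$ and for its class. In order to prove the two theorems together, we attach to $X$ a pair of $\Q$-vector spaces $(P,Q)=(P_X,Q_X)$ in one of the following two ways.

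\begin{itemize}
\item[(a)] $P=\CH^1(X)_{\rm hom}$, and $Q\subset\CH^2(X)$ is spanned by the products of two elements of $P$.
\item[(b)] Assuming $n=\dim X\geq2$, $P=\CH^1(X)$, and $Q$ is the quotient of the span of the products of two elements of $P$ by the subspace annihilated by all products of $n-2$ elements of $P$.
\end{itemize}

In both cases the product gives a surjection ${\rm Sym}^2P\rightarrow Q$, and for an ample divisor $H$, multiplication by $H^{n-2}$ is a well defined map $Q\rightarrow\CH_0(X)$ when $n\geq2$. The \emph{length} $\ell(z)$ of $z\in Q$ is the smallest $m$ such that $z=x_1y_1+\ldots+x_my_m$ with $x_i,y_i\in P$. It is subadditive, and $\ell(-z)=\ell(z)$. We say that a linear isomorphism $\psi:P_X\rightarrow P_Y$ is \emph{multiplicative} if ${\rm Sym}^2\psi$ descends to an isomorphism $Q_X\rightarrow Q_Y$. The latter is also denoted by $\psi$, and it preserves lengths. We will deduce Theorems \ref{theoabelian} and \ref{theogeneral} from

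\begin{theo}\label{theopairing}
In either case (a) or (b), assume that $X$ has Albanese dimension $\geq2$, and let $\psi:P_X\rightarrow P_Y$ be a multiplicative isomorphism. Then there exist a unique $\sigma\in\Aut(\C)$ and a unique quasi-isogeny $u:J_{X^\sigma}\rightarrow J_Y$ such that $\psi=u\circ\sigma_*$ on $J_X(\C)_\Q$.
\end{theo}

\subsection{Fields of definition}
We fix models of $X$ and $Y$ over a countable algebraically closed field $k\subset\C$. The group $\Aut(\C/k)$ then acts on $P$ and $Q$, preserving products and lengths. By Chow's rigidity theorem, abelian subvarieties and homomorphisms of abelian varieties defined over $k$ are themselves defined over $k$. A \emph{small field} will be a countable algebraically closed field $L$ with $k\subset L\subset\C$.

The \emph{locus} over $L$ of a complex point $w$ of an $L$-variety is the smallest closed subvariety $W$ defined over $L$ and containing $w$. We then say that $w$ is a \emph{generic} point of $W$ over $L$. The generic points of $W$ form one orbit under $\Aut(\C/L)$. Several points are \emph{independent} if they form a generic point of the product of their loci. In an abelian variety, the locus of the sum of two independent points is the sum $W+W'$ of their loci. We note that
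\begin{equation}\label{eqelliptic}
\begin{minipage}{0.85\textwidth}
if $W$ and $W'$ have positive dimension and $W+W'$ is a curve, then $W$, $W'$ and $W+W'$ are translates of the same elliptic curve.
\end{minipage}
\end{equation}
Indeed, $W+w'=W+W'$ for all $w'\in W'$, so that $W'-W'$ stabilizes $W$.

Let $P(L)\subset P$ be the subspace of classes defined over $L$. It is countable. As the N\'eron--Severi group does not change under extension of algebraically closed fields, we have $P=P(k)+J_X(\C)_\Q$. As $J_X(L)$ is divisible and contains all the torsion points, it follows that
\begin{equation}\label{eqquotient}
P/P(L)=J_X(\C)/J_X(L).
\end{equation}
For a subset $E\subset P$, we denote by $L\langle E\rangle$ the smallest algebraically closed extension of $L$ in $\C$ over which all elements of $E$ are defined. It is the algebraic closure of the field generated over $L$ by the coordinates of points of $J_X(\C)$ representing these elements in (\ref{eqquotient}).

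Assume $J_X\neq0$. By a \emph{test curve} we mean a smooth projective curve $C\subset J_X$ defined over $k$, which passes through the origin and generates $J_X$, together with a finite morphism $\varphi:C\rightarrow\mathbb{P}^1$ defined over $k$. A general complete intersection through the origin provides one. If $r\in C(\C)$ and $\varphi(r)=t\in\C$, then $k\langle r\rangle=\overline{k(t)}$. Hence, for small fields $L$ and $M$,
\begin{equation}\label{eqinclusion}
P(L)\subset P(M)\quad\Longleftrightarrow\quad L\subset M.
\end{equation}

Finally, all the relations that we will use have the following origin. Let $C$ be any smooth projective curve, and let $\mathcal{D},\mathcal{E}\in\CH^1(C\times X)$ be classes whose fibers $\mathcal D_r$, $\mathcal E_r$, for $r\in C(\C)$, belong to $P$. The correspondence $\mathcal D\cdot\mathcal E$ defines a homomorphism
\begin{equation}\label{eqrho}
\rho:J_C(\C)\rightarrow Q,\qquad \rho\Big(\sum_i n_ir_i\Big)=\sum_i n_i\,\mathcal D_{r_i}\mathcal E_{r_i}.
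\end{equation}
In particular, let $r\mapsto x_r$ be a morphism $C\rightarrow J_X$, with $x_o=0$ for some $o\in C$. Taking for $\mathcal D=\mathcal E$ the pull-back of the Poincar\'e class, we get
\begin{equation}\label{eqsquares}
x_{r_1}^2+\ldots+x_{r_d}^2=0\quad\text{for any divisor }r_1+\ldots+r_d\in|d\,o|.
\end{equation}

\subsection{Infinitesimal invariants}
We use the infinitesimal invariants of \cite{voisinsurfaces} (see also \cite[Section 2]{voisinpirola}) in the simplest case, that of a constant family. Let $L$ be a small field and let $\Omega_L:=\Omega_{\C/L}$. A class $z\in\CH^p(X)$ is the fiber $\mathcal Z_w$ of a class $\mathcal Z\in\CH^p(W\times X_L)$, where $W$ is a smooth affine $L$-variety and $w\in W(\C)$ is generic over $L$. The cycle class of $\mathcal Z$ belongs to
$$H^p(W\times X_L,\Omega^p)=\bigoplus_i H^0(W,\Omega_W^i)\otimes_L H^p(X_L,\Omega_{X_L}^{p-i}).$$
Evaluating at $w$, we get
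$$[z]_L\in\bigoplus_i{\textstyle\bigwedge^i}\Omega_L\otimes_\C H^p(X,\Omega_X^{p-i}).$$
As $\CH^*(X)$ is the direct limit of the rings $\CH^*(W\times X_L)$, the map $z\mapsto[z]_L$ is well defined and is a ring homomorphism. The \emph{infinitesimal invariant}
$$\delta_Lz\in{\textstyle\bigwedge^p}\Omega_L\otimes H^p(X,\cO_X)$$
is the component $i=p$ of $[z]_L$. For $p>0$, it vanishes if $z$ is defined over $L$.

The map $\delta_L$ is well defined on $Q$. This has to be checked in case (b). If $H$ is an ample divisor defined over $k$, with class $h\in H^1(X,\Omega_X)$, and if $z\in\CH^2(X)$ satisfies $zH^{n-2}=0$, then $\delta_Lz\cup h^{n-2}=0$. Hence $\delta_Lz=0$ by the hard Lefschetz theorem.

For $x\in P$ and a derivation $\partial\in{\rm Der}_L(\C)=\Omega_L^*$, we denote by $\partial x\in H^1(X,\cO_X)$ the contraction of $\delta_Lx$ with $\partial$. If $x\in J_X(\C)$, this is the Kodaira--Spencer class of the first order deformation of $x$ defined by $\partial$. With the usual identification of $H^1(X,\cO_X)$ with the tangent spaces of $J_X$, it is thus the tangent vector at $x$ obtained by applying $\partial$ to the coordinates of $x$. We will use the two following consequences.
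\begin{itemize}
\item For $x\in J_X(\C)$, the vectors $\partial x$ form the tangent space at $x$ to the locus of $x$ over $L$.
\item For $x\in P$, one has $\partial x=0$ if and only if $\partial$ vanishes on $L\langle x\rangle$. In particular, the kernel of $\delta_L$ on $P$ is $P(L)$.
\end{itemize}
By multiplicativity, the equation $\delta_L(xy)=0$, for $x,y\in P$, is equivalent to
\begin{equation}\label{eqsymmetric}
\partial x\cup\partial' y=\partial' x\cup\partial y\ \ {\rm in}\ H^2(X,\cO_X),\quad\text{for all }\partial,\partial'\in{\rm Der}_L(\C).
\end{equation}

The next lemma is the argument of Mumford and Roitman, adapted to our notion of length.

\begin{lemm}\label{lemumford}
Let $z\in Q$ and let $L$ be a small field. If the finite sums of conjugates of $z$ under $\Aut(\C/L)$ have bounded length, then $\delta_Lz=0$.
\end{lemm}

\begin{proof}
Let $N$ be a bound for the lengths, and $q:=\dim J_X$. For $x\in P$, we have $\delta_Lx\in U\otimes H^1(X,\cO_X)$ for some subspace $U\subset\Omega_L$ of dimension $\leq q$. Hence, if $\ell(z')\leq N$, then
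\begin{equation}\label{eqrankbound}
\delta_Lz'\in{\textstyle\bigwedge^2}U'\otimes H^2(X,\cO_X)\quad\text{for some }U'\subset\Omega_L\text{ with }\dim U'\leq 2Nq.
\end{equation}
Lift $z$ to $\CH^2(X)$ and write it as $\mathcal Z_w$ as above. If $\delta_Lz\neq0$, there is a linear form $\lambda$ on $H^2(X_L,\cO_{X_L})$ which, applied to the class of $\mathcal Z$, gives a nonzero $2$-form $\omega$ on $W$. Let $(w_1,\ldots,w_m)$ be a generic point of $W^m$ over $L$. The classes $\mathcal Z_{w_i}$ are conjugates of $z$. If $z'$ is their sum, $\lambda(\delta_Lz')$ is the value of $\sum_i{\rm pr}_i^*\omega$ at the generic point of $W^m$, and this form has rank $\geq2m$. For $m>Nq$, this contradicts (\ref{eqrankbound}).
\end{proof}

\section{Construction of the field automorphism}\label{secfield}

\subsection{The equation $\delta_L(xy)=0$}
There are two obvious reasons for the products of a set of divisors to have zero infinitesimal invariant: the divisors may depend on a single parameter, or they may come from a curve dominated by $X$. We show that these are the only ones.

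\begin{prop}\label{proprankone}
Let $L$ be a small field and let $E\subset P$ be a subspace such that $\delta_L(xy)=0$ for all $x,y\in E$. Then at least one of the following holds.

(i) The field $L\langle E\rangle$ has transcendence degree $\leq1$ over $L$.

(ii) There is a morphism $f:X\rightarrow\Gamma$ onto a smooth projective curve such that $E\subset P(L)+f^*J_\Gamma(\C)_\Q$.
\end{prop}

\begin{proof}
The hypothesis and the conclusions depend only on the image of $E$ in $P/P(L)$. By (\ref{eqquotient}), we can thus replace $E$ by a subgroup of $J_X(\C)$. Let $V\subset H^1(X,\cO_X)$ be the complex vector space spanned by the $\partial x$, for $x\in E$ and $\partial\in{\rm Der}_L(\C)$.

Assume first that the cup product is not identically zero on $V$. Let $\omega(x,\partial)\in H^0(X,\Omega_X)$ be the complex conjugate of $\partial x$. By (\ref{eqsymmetric}),
\begin{equation}\label{eqforms}
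\omega(x,\partial)\wedge\omega(y,\partial')=\omega(x,\partial')\wedge\omega(y,\partial)\quad\text{for all }x,y\in E.
\end{equation}
Taking $x=y$, we see that for fixed $x$ the forms $\omega(x,\partial)$ are proportional over $\C(X)$. Choose $x,y,\partial_0,\partial_1$ such that $\omega(x,\partial_0)\wedge\omega(y,\partial_1)\neq0$, and let
$$\alpha:=\omega(x,\partial_0),\qquad\beta:=\omega(y,\partial_0).$$
By (\ref{eqforms}), $\beta\neq0$. As $\beta$ is proportional to $\omega(y,\partial_1)$, we have $\alpha\wedge\beta\neq0$. For any $\partial$, we can write $\omega(x,\partial)=a\alpha$ and $\omega(y,\partial)=b\beta$ with $a,b\in\C(X)$, and (\ref{eqforms}) gives $a=b$. The forms $\alpha$, $\beta$, $a\alpha$, $a\beta$ are holomorphic, hence closed. Thus $da\wedge\alpha=da\wedge\beta=0$, and $a$ is a constant. Let now $z$ be any element of $E$. By (\ref{eqforms}), the form $\omega(z,\partial)-a\,\omega(z,\partial_0)$ has zero wedge product with both $\alpha$ and $\beta$, so it vanishes. We conclude that
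$$(\partial-\overline{a}\,\partial_0)z=0\quad\text{for all }z\in E.$$
The derivations vanishing on $L\langle E\rangle$ thus form a subspace of codimension $\leq1$ in ${\rm Der}_L(\C)$, which is (i).

Assume now that the cup product vanishes on $V$ and that (i) does not hold. We claim that there is a morphism $f:X\rightarrow\Gamma$ onto a smooth projective curve with
\begin{equation}\label{eqVcurve}
V\subset f^*H^1(\Gamma,\cO_\Gamma).
\end{equation}
If $\dim V\geq2$, this is the Castelnuovo--de Franchis theorem (see \cite{catanese}), applied to the space of $1$-forms conjugate to $V$. If $\dim V\leq1$, the locus over $L$ of each element of $E$ has dimension $\leq1$. As (i) does not hold, there are independent $x,y\in E$ whose loci are curves. The locus of $x+y\in E$ is then a curve too, and by (\ref{eqelliptic}), $V$ is the tangent space of an elliptic curve in $J_X$. We take for $\Gamma$ the dual elliptic curve, and for $f$ the composition $X\rightarrow{\rm Alb}(X)\rightarrow\Gamma$. This proves the claim.

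The abelian subvariety $G:=f^*J_\Gamma\subset J_X$ is defined over $k$. By (\ref{eqVcurve}), the image in $J_X/G$ of any $x\in E$ is annihilated by all derivations over $L$. It is therefore an $L$-point, and it lifts to $J_X(L)$. This gives (ii).
\end{proof}

The following consequence will allow us to exclude case (ii).

\begin{lemm}\label{lenocomplement}
Assume that $X$ has Albanese dimension $\geq2$, and let $k\subsetneq L\subsetneq L_1$ be small fields. There is no subspace $E\subset P$ such that $xy=0$ in $Q$ for all $x,y\in E$ and $P(L_1)\subset P(L)+E$.
\end{lemm}

\begin{proof}
Assume that $E$ exists. We can replace it by $E\cap P(L_1)$. We apply Proposition \ref{proprankone} to $E$, over the field $k$.

In case (ii), let $G:=f^*J_\Gamma$. Every $L_1$-point of $J_X/G$ lifts to $J_X(L_1)$, hence is an $L$-point. It follows that $G=J_X$, so that all holomorphic $1$-forms on $X$ come from $\Gamma$. This contradicts our assumption on $X$.

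In case (i), the field $F:=k\langle E\rangle\subset L_1$ has transcendence degree $\leq1$ over $k$, and by (\ref{eqquotient}),
$$J_X(L_1)=J_X(L)+J_X(F).$$
By (\ref{eqinclusion}), $F$ is not contained in $L$, so $F=\overline{k(t)}$ with $t$ transcendental over $L$. Choose $s\in L\setminus k$, a test curve $(C,\varphi)$, and $r\in C(L_1)$ with $\varphi(r)=s+t$. Write $r=a+b$ with $a\in J_X(L)$ and $b\in J_X(F)$. As $s+t$ belongs neither to $F$ nor to $L$, neither $a$ nor $b$ is defined over $k$. These two points are independent over $k$, and the locus of their sum is $C$. By (\ref{eqelliptic}), $C$ is a translate of an elliptic curve. This is impossible, since $C$ contains the origin and generates $J_X$, which has dimension $\geq2$.
\end{proof}

\subsection{Groups of cycles of bounded length}
From now on, $\psi:P_X\rightarrow P_Y$ is a multiplicative isomorphism. The following is the key step of the proof.

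\begin{prop}\label{propbounded}
Let $L$ and $L'$ be small fields such that $L$ has infinite transcendence degree over $k$ and $\psi(P_X(L))\subset P_Y(L')$. Let $L_1$ be a small field of transcendence degree $1$ over $L$. Then
$$\delta_{L'}(\psi(x)\psi(y))=0\quad\text{for all }x,y\in P_X(L_1).$$
\end{prop}

\begin{proof}
There exist a smooth projective curve $C$ over $L$, a point $r\in C(L_1)$, and classes $\mathcal D,\mathcal E\in\CH^1(C\times X_L)$, such that $x=\mathcal D_r$ and $y=\mathcal E_r$. All the fibers of $\mathcal D$ and $\mathcal E$ belong to $P_X$, since they are algebraically equivalent to $x$ and $y$. Let $o\in C(L)$ and let $\rho:J_C(\C)\rightarrow Q_X$ be the homomorphism (\ref{eqrho}). If $\gamma$ is the genus of $C$, any element of $J_C(\C)$ is of the form $r_1+\ldots+r_\gamma-\gamma o$. Thus
\begin{equation}\label{eqlength}
\ell(\rho(j))\leq N:=\gamma+1\quad\text{for all }j\in J_C(\C).
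\end{equation}

The curve $C$ and the classes $\mathcal D$, $\mathcal E$ are defined over a small field $F\subset L$ of finite transcendence degree over $k$, and $\rho$ commutes with $\Aut(\C/F)$. As $L$ has infinite transcendence degree over $F$, we can choose an infinite sequence $c_1,c_2,\ldots\in J_C(L)$ of points which are generic and independent over $F$. We set
\begin{equation}\label{eqLambda}
\Lambda:=\{z\in Q_X\ :\ \ell(z+\rho(c_i))\leq N\text{ for all but finitely many }i\}.
\end{equation}
By (\ref{eqlength}), $\Lambda$ contains $0$ and its elements have length $\leq 2N$.

\begin{claim}\label{claimtranslation}
The set $\Lambda$ is stable under translation by $\rho(j)$, for every $j\in J_C(\C)$.
\end{claim}

Let us first finish the proof assuming the claim. As $\psi$ preserves lengths,
$$\psi(\Lambda)=\{z\in Q_Y\ :\ \ell(z+\psi(\rho(c_i)))\leq N\text{ for all but finitely many }i\}.$$
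Each $\rho(c_i)$ is a sum of products of elements of $P_X(L)$, so $\psi(\rho(c_i))$ is a sum of products of elements of $P_Y(L')$, and is fixed by $\Aut(\C/L')$. It follows that $\psi(\Lambda)$ is stable under $\Aut(\C/L')$. By the claim, it is also stable under translation by
$$z_0:=\psi(\rho(r-o))=\psi(x)\psi(y)-\psi(\mathcal D_o)\psi(\mathcal E_o).$$
It is therefore stable under translation by every conjugate of $z_0$ under $\Aut(\C/L')$. As it contains $0$, it contains all the finite sums of these conjugates, which thus have length $\leq2N$. By Lemma \ref{lemumford}, $\delta_{L'}z_0=0$. Since $\psi(\mathcal D_o)$ and $\psi(\mathcal E_o)$ are defined over $L'$, we get $\delta_{L'}(\psi(x)\psi(y))=0$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claimtranslation}]
Let $z\in\Lambda$ and $j\in J_C(\C)$. Choose a small field $F'\supset F$, of finite transcendence degree $e$ over $F$, such that $j\in J_C(F')$ and $z$ is a sum of products of elements of $P_X(F')$. For every $m$, the field $F'(c_1,\ldots,c_m)$ has transcendence degree $\geq m\gamma-e$ over $F'$. Hence all the $c_i$, with at most $e$ exceptions, are generic points of $J_C$ over $F'$. If $c_i$ is generic over $F'$, so is $j+c_i$, and there exists $\tau\in\Aut(\C/F')$ with $\tau(c_i)=j+c_i$. Then
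$$\tau(z+\rho(c_i))=z+\rho(j)+\rho(c_i).$$
As $\tau$ preserves lengths, we conclude that $z+\rho(j)\in\Lambda$.
\end{proof}

\subsection{Algebraic dependence}
We assume in the rest of this section that $X$ has Albanese dimension $\geq2$.

\begin{lemm}\label{leY}
The variety $Y$ has Albanese dimension $\geq2$.
\end{lemm}

\begin{proof}
Otherwise, all the classes in $J_Y(\C)_\Q$ are pulled back from the same curve or are zero, so their products vanish. Let $E:=\psi^{-1}(J_Y(\C)_\Q)$. As $P_Y(k)$ is countable, there is a small field $L\neq k$ with $\psi^{-1}(P_Y(k))\subset P_X(L)$. Then $P_X=P_X(L)+E$, which contradicts Lemma \ref{lenocomplement}.
\end{proof}

The situation is thus symmetric in $X$ and $Y$. Let us say that a pair $(L,L')$ of small fields is \emph{matched} if both fields have infinite transcendence degree over $k$ and
$$\psi(P_X(L))=P_Y(L').$$
By (\ref{eqinclusion}), each member of a matched pair determines the other, and this correspondence preserves inclusions in both directions.

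\begin{prop}\label{propmatched}
Let $(L,L')$ be a matched pair, and let $L_1$ be a small field of transcendence degree $1$ over $L$. There is a small field $L_1'$ of transcendence degree $1$ over $L'$ such that $(L_1,L_1')$ is matched.
\end{prop}

\begin{proof}
By Proposition \ref{propbounded}, we can apply Proposition \ref{proprankone} on $Y$, over the field $L'$, to $E:=\psi(P_X(L_1))$. In case (ii), we get
$$P_X(L_1)\subset P_X(L)+\psi^{-1}(f^*J_\Gamma(\C)_\Q).$$
The products of elements of the last summand vanish, because $\CH^2(\Gamma)=0$ and $\psi$ is multiplicative. This contradicts Lemma \ref{lenocomplement}. Hence $L_1':=L'\langle E\rangle$ has transcendence degree $\leq1$ over $L'$. It is different from $L'$, since $E$ strictly contains $P_Y(L')$.

The same argument applied to $\psi^{-1}$ and $L_1'$ gives a small field $L_2$, of transcendence degree $1$ over $L$, such that
$$P_X(L_1)\subset\psi^{-1}(P_Y(L_1'))\subset P_X(L_2).$$
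By (\ref{eqinclusion}), $L_1\subset L_2$. Thus $L_1=L_2$, and both inclusions are equalities.
\end{proof}

For an extension $K\subset M$ of algebraically closed fields, let $\mathbb{G}(M/K)$ be the set of algebraically closed intermediate fields of finite transcendence degree over $K$, ordered by inclusion. This ordered set is equivalent to the combinatorial geometry of algebraic dependence over $K$. We will use the following analogue of the fundamental theorem of projective geometry.

\begin{theo}[Evans--Hrushovski \cite{evanshrushovski}; see also {\cite[Theorem 4.2]{gismatullin}}]\label{theoEH}
If $M$ has transcendence degree $\geq5$ over $K$, every automorphism of the ordered set $\mathbb G(M/K)$ is induced by a field automorphism $\sigma$ of $M$ with $\sigma(K)=K$.
\end{theo}

\begin{coro}\label{corosigma}
There exist a small field $L_0$ and $\sigma\in\Aut(\C)$ such that $\sigma(L_0)=L_0$ and
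$$\psi(P_X(L))=P_Y(\sigma(L))\quad\text{for all }L\in\mathbb G(\C/L_0).$$
\end{coro}

\begin{proof}
Start with a small field $K_1$ of infinite transcendence degree over $k$. By countability, we can construct an increasing sequence of small fields $K_i$ such that
$$\psi(P_X(K_i))\subset P_Y(K_{i+1}),\qquad\psi^{-1}(P_Y(K_i))\subset P_X(K_{i+1}).$$
If $L_0$ is their union, the pair $(L_0,L_0)$ is matched. By Proposition \ref{propmatched} and induction on the transcendence degree, every $L\in\mathbb G(\C/L_0)$ belongs to a matched pair $(L,L')$ with $L'\in\mathbb G(\C/L_0)$. By symmetry, every $L'$ occurs in this way. Thus $L\mapsto L'$ is an automorphism of the ordered set $\mathbb G(\C/L_0)$, and Theorem \ref{theoEH} applies.
\end{proof}

\section{Proof of Theorems \ref{theoabelian} and \ref{theogeneral}}\label{secproofs}

\subsection{The equation $c\cdot x=0$}
To prove that $\psi$ is exactly of the form $u\circ\sigma_*$, we need to control the divisors $c$ whose products with all divisors homologous to zero vanish. The second half of the following proof is a variant of the method used by Rosenschon and Saito \cite{rosenschonsaito} to detect exterior products of cycles.

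\begin{lemm}\label{leradical}
Let $Y$ have dimension $n$ and Albanese dimension $\geq2$, and let $H$ be an ample divisor on $Y$. Let $c\in\CH^1(Y)$ be a nonzero class such that $c\,x\,H^{n-2}=0$ in $\CH_0(Y)$ for all $x\in J_Y(\C)$. Then $\deg(c^2H^{n-2})<0$.
\end{lemm}

\begin{proof}
Let $[c]$ and $h$ be the cohomology classes of $c$ and $H$. Composing $x\mapsto c\,x\,H^{n-2}$ with the Albanese map, we get the homomorphism $J_Y(\C)_\Q\rightarrow{\rm Alb}(Y)(\C)_\Q$ induced by
$$[c]\,h^{n-2}:H^1(Y,\Q)\rightarrow H^{2n-1}(Y,\Q).$$
This last map therefore vanishes. Let $\theta\in H^2(Y,\Q)$ be the pull-back of an ample class on ${\rm Alb}(Y)$. It is a sum of products of classes of degree $1$, so $[c]\,\theta\,h^{n-2}=0$. As the Albanese dimension is $\geq2$, we have $\theta^2h^{n-2}>0$. By the Hodge index theorem, $\deg(c^2H^{n-2})<0$ unless $[c]=0$.

It remains to show that $[c]=0$ implies $c=0$. Let $C\subset J_Y$ be a test curve and let $\mathcal D\in\CH^1(C\times Y)$ be the restriction of the Poincar\'e class, normalized so that $[\mathcal D]\in H^1(C,\Q)\otimes H^1(Y,\Q)$. As $C$ generates $J_Y$, the class $[\mathcal D]$ induces a surjection $H_1(C,\Q)\rightarrow H^1(Y,\Q)$. The $1$-cycle
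$$Z:=\mathcal D\cdot{\rm pr}_Y^*(c\,H^{n-2})\in\CH_1(C\times Y)$$
is homologous to zero, and its restriction to each fiber $\{r\}\times Y$ vanishes. By \cite{blochsrinivas}, it is supported on finitely many fibers. We can thus write
\begin{equation}\label{eqvertical}
Z=\sum_j(r_j-o)\times Z_j+o\times Z_0,
\end{equation}
with $r_j,o\in C$ and $Z_j,Z_0\in\CH_1(Y)$. The cycle $Z_0={\rm pr}_{Y*}Z$ is homologous to zero.

For a rational Hodge structure $M$ of weight $2m-1$, write $J(M):=M_\C/(F^mM_\C+M)$. Let $T$ be the quotient of $H^{2n-2}(Y,\Q)$ by the classes of curves. By the K\"unneth decomposition, $H^1(C,\Q)\otimes T$ is a quotient of $H^{2n-1}(C\times Y,\Q)$, and (\ref{eqvertical}) shows that the Abel--Jacobi invariant of $Z$ has zero image in $J(H^1(C,\Q)\otimes T)$. On the other hand, the Abel--Jacobi map is compatible with correspondences. Hence this image is also the image of $c\in J(H^1(Y,\Q))$ under the map induced by
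$$\mu:H^1(Y,\Q)\rightarrow H^1(C,\Q)\otimes T,\qquad\mu(\alpha)=[\mathcal D]\cup\alpha\cup h^{n-2}.$$
Up to a Tate twist, $\mu$ is a morphism of polarizable Hodge structures. If it is injective, it has a left inverse, and we get $c=0$.

If $\mu$ were not injective, its complexified kernel would contain a nonzero holomorphic $1$-form $\alpha$, and $\beta\cup\alpha\cup h^{n-2}$ would vanish in $T_\C$ for all $\beta\in H^1(Y,\C)$. But there is a holomorphic $1$-form $\beta$ with $\beta\wedge\alpha\neq0$. By the hard Lefschetz theorem, $\beta\cup\alpha\cup h^{n-2}$ is then a nonzero class of type $(n,n-2)$, so it does not vanish in $T_\C$.
\end{proof}

\subsection{Proof of Theorem \ref{theopairing}}
We first prove the existence of $\sigma$ and $u$. Let $L_0$ and $\sigma$ be given by Corollary \ref{corosigma}. We replace $X$ by $X^\sigma$, $\psi$ by $\psi\circ\sigma_*^{-1}$, and $k$ by $L_0$. We then have
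\begin{equation}\label{eqsamefields}
\psi(P_X(L))=P_Y(L)\quad\text{for all }L\in\mathbb G(\C/k),
\end{equation}
and we must show that $\psi$ agrees with a quasi-isogeny on $J_X(\C)_\Q$. In the next two lemmas, genericity, independence and derivations are all relative to $k$. The first lemma is close to a result of Ziegler on generic types \cite{ziegler}; we give a direct proof.

\begin{lemm}\label{leisogeny}
There is a quasi-isogeny $u:J_X\rightarrow J_Y$ such that $\epsilon:=\psi-u$ maps $J_X(\C)_\Q$ into $P_Y(k)$.
\end{lemm}

\begin{proof}
Let $x$ be a generic point of $J_X$. The vectors $\partial x$ fill $H^1(X,\cO_X)$. By (\ref{eqsamefields}), $\psi(x)$ is defined over $k\langle x\rangle$, so $\partial x=0$ implies $\partial\psi(x)=0$. There is thus a unique linear map $M(x):H^1(X,\cO_X)\rightarrow H^1(Y,\cO_Y)$ such that
$$\partial\psi(x)=M(x)\,\partial x\quad\text{for all }\partial.$$
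If $x$ and $x'$ are generic and independent, then $x+x'$ is generic, and the additivity of $\psi$ gives
$$M(x+x')(\partial x+\partial x')=M(x)\,\partial x+M(x')\,\partial x'.$$
The pair $(\partial x,\partial x')$ is arbitrary, hence $M(x)=M(x')$. Given two generic points, there is a third one which is independent of each of them. Thus $M(x)=M$ does not depend on the generic point $x$.

Let $y\in J_Y(k\langle x\rangle)$ represent $\psi(x)$ modulo $P_Y(k)$, and let $W\subset J_X\times J_Y$ be the locus of $(x,y)$. The tangent space to $W$ at $(x,y)$ is the graph of $M$, so $M$ is defined over $k\langle x\rangle$. It is likewise defined over $k\langle x'\rangle$ for $x'$ independent of $x$, hence over $k$. The Gauss map of $W$ thus takes a $k$-rational value at a generic point, and is constant. It follows that $W$ is a translate of an abelian subvariety, which defines an element $u\in{\rm Hom}(J_X,J_Y)\otimes\Q$ with differential $M$.

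We have $\delta_k(\psi(x)-u(x))=0$ for generic $x$, hence for all $x$, since any point is a difference of two generic points. This says that $\epsilon$ takes values in $P_Y(k)$. Finally, $u$ induces the same map $J_X(\C)/J_X(k)\rightarrow J_Y(\C)/J_Y(k)$ as $\psi$. This map is bijective by (\ref{eqquotient}) and (\ref{eqsamefields}), so $u$ is a quasi-isogeny.
\end{proof}

\begin{lemm}\label{leepsilon}
One has $\epsilon=0$.
\end{lemm}

\begin{proof}
Let $C\subset J_X$ be a test curve, with origin $o$, and write $x_r\in J_X(\C)$ for the point defined by $r\in C(\C)$. Let $\Sigma$ be the set of differences $x_r-x_{r'}$, where $(r,r')$ is a generic point of $C\times C$. It is an orbit of $\Aut(\C/k)$. It generates the group $J_X(\C)$, because a sum of sufficiently many independent elements of $\Sigma$ is a generic point of $J_X$.

Choose $d$ such that $|d\,o|$ is very ample. Any generic point $(r_1,r_2)$ of $C\times C$ can be completed to a generic member $r_1+\ldots+r_d$ of $|d\,o|$. Put $y_i:=u(x_{r_i})$ and $e_i:=\epsilon(x_{r_i})\in P_Y(k)$. Applying $\psi$ to (\ref{eqsquares}), we get
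\begin{equation}\label{eqperturbed}
\sum_{i=1}^d(y_i+e_i)^2=0\quad{\rm in}\ Q_Y.
\end{equation}
The Galois group of the generic hyperplane section of a curve in characteristic $0$ is the full symmetric group \cite[Chapter III, \S1]{acgh}. Hence there exists $\tau\in\Aut(\C/k)$ which exchanges $r_1$ and $r_2$ and fixes the other $r_i$. It commutes with $u$ and fixes all the $e_i$. Subtracting from (\ref{eqperturbed}) its image under $\tau$, we obtain
$$(y_1-y_2)(e_1-e_2)=0\quad{\rm in}\ Q_Y.$$
The set of $x\in J_X(\C)$ such that $u(x)(e_1-e_2)=0$ is a subgroup, which is stable under $\Aut(\C/k)$ and meets $\Sigma$. It is thus the whole of $J_X(\C)$. As $u$ is surjective, $\epsilon(x_{r_1}-x_{r_2})=e_1-e_2$ belongs to the subspace
$$R:=\{c\in P_Y\ :\ c\,y=0\text{ in }Q_Y\text{ for all }y\in J_Y(\C)\}.$$
This holds for every generic point $(r_1,r_2)$. Thus $\epsilon(\Sigma)\subset R$, and the whole image of $\epsilon$ is contained in $R$.

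We now multiply (\ref{eqperturbed}) by $H^{n-2}$, where $H$ is ample on $Y$ and $n=\dim Y$, and take degrees. As the $y_i$ are homologous to zero, we get
$$\sum_i\deg(e_i^2H^{n-2})=0.$$
Since the $e_i$ belong to $R$, Lemmas \ref{leY} and \ref{leradical} show that they all vanish. Hence $\epsilon$ vanishes on $\Sigma$, and so on $J_X(\C)$.
\end{proof}

It remains to prove uniqueness. We return to the original $X$ and $k$, and assume that $u\circ\sigma_*=u'\circ\sigma'_*$ on $J_X(\C)_\Q$. Let $\tau:=\sigma'\sigma^{-1}$, and let $L$ be a small field containing $\sigma(k)$ and $\sigma'(k)$. The quasi-isogenies $u$ and $u'$ are defined over $L$. Let $(C,\varphi)$ be a test curve in $J_X$. Given $t\in\C$, choose $r\in C(\C)$ with $\varphi(r)=\sigma^{-1}(t)$. The point $\sigma_*r$ is defined over $\overline{L(t)}$, hence so is $\sigma'_*r$, and it follows that
$$\tau(t)=\sigma'(\varphi(r))\in\overline{L(t)}.$$
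For $t\notin L$, we can thus write $d\tau(t)=m(t)\,dt$ in $\Omega_L$. If $s$ and $t$ are algebraically independent over $L$, the additivity of $\tau$ gives $m(s)=m(s+t)=m(t)$. Hence $m$ is constant, and it is nonzero because $\tau(\C\setminus L)$ is uncountable. Computing $d\tau(st)$ in two ways, we now get
$$m\,(s\,dt+t\,ds)=m\,(\tau(s)\,dt+\tau(t)\,ds).$$
Thus $\tau$ is the identity on $\C\setminus L$, hence on $\C$. We conclude that $\sigma=\sigma'$ and $u=u'$, and Theorem \ref{theopairing} is proved.\qed

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{theogeneral}]
The map $\Psi$ is automatically $\Q$-linear. The ideal $I_X:=\CH^{\geq1}(X)$ is the nilradical of $\CH^*(X)$, and $n=\dim X$ is the largest integer such that $I_X^n\neq0$. Hence $\Psi(I_X)=I_Y$ and $\dim Y=n\geq2$. We next observe that
\begin{equation}\label{eqannihilator}
\CH^{\geq2}(X)=\{z\in I_X\ :\ z\,I_X^{n-1}=0\}.
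\end{equation}
Indeed, let $z_1$ be the component of $z\in I_X$ in $\CH^1(X)$. The condition on the right says that $z_1$ is annihilated by all products of $n-1$ divisors. This implies that $z_1$ is homologous to zero, by the Hodge index theorem. It then implies that $z_1=0$, since for $H$ ample, multiplication by $H^{n-1}$ induces an isogeny $J_X\rightarrow{\rm Alb}(X)$.

By (\ref{eqannihilator}) and its analogue for $Y$, the map $\Psi$ sends $\CH^{\geq2}(X)$ onto $\CH^{\geq2}(Y)$ and induces an isomorphism $\psi:\CH^1(X)\rightarrow\CH^1(Y)$. For dimension reasons,
$$\Psi(x_1\cdots x_n)=\psi(x_1)\cdots\psi(x_n)\quad\text{for all }x_1,\ldots,x_n\in\CH^1(X).$$
Hence $\psi$ is multiplicative in the sense of case (b), and we apply Theorem \ref{theopairing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoabelian}]
An isogeny induces a graded isomorphism of Chow rings, since multiplication by a nonzero integer does \cite{beauville}. Thus (iii) implies (i) and (ii). As an abelian variety is isogenous to its dual, (i) implies (iii) by Theorem \ref{theogeneral}.

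Let now $\psi$ be as in (ii). By Theorem \ref{theopairing}, it suffices to show that $\psi$ is multiplicative in the sense of case (a). For this, it is enough to see that, for any abelian variety, the kernel $K$ of (\ref{eqproduct}) is spanned by the sums of squares that it contains. Write an element $\kappa\in K$ as $\sum_ix_i^2-\sum_jy_j^2$. Applying (\ref{eqsquares}), for $d$ large, to the normalization of a curve passing through $0$ and $y_j$, we find a sum of squares $s_j$ such that $y_j^2+s_j\in K$. Then
$$\kappa=\Big(\sum_ix_i^2+\sum_js_j\Big)-\sum_j(y_j^2+s_j)$$
is a difference of two sums of squares which belong to $K$.
\end{proof}

\subsection{Consequences for the Pontryagin ring and for automorphisms}
Let $R^*(A)\subset\CH^*(A)$ be the graded $\Q$-subalgebra generated by $\CH^1(A)_{\rm hom}$. If $\mathfrak m$ is its nilradical, the pair $(P_A,Q_A)$ of case (a) is $(\mathfrak m/\mathfrak m^2,\mathfrak m^2/\mathfrak m^3)$. The Fourier transform \cite{beauville1} turns the Pontryagin product $*$ into the intersection product, and sends the class of a point of $A$ to the exponential of the corresponding divisor on the dual abelian variety $\widehat A$. It thus identifies the rings $(\CH_0(A),*)$ and $R^*(\widehat A)$, and Theorem \ref{theopairing} gives

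\begin{coro}
Let $A$ and $B$ be complex abelian varieties, with $\dim A\geq2$. The Pontryagin rings $(\CH_0(A),*)$ and $(\CH_0(B),*)$ are isomorphic if and only if $B$ is isogenous to a conjugate of $A$.
\end{coro}

A graded automorphism of $R^*(A)$ is determined by its action in degree $1$. Theorem \ref{theopairing} therefore also computes the group of these automorphisms.

\begin{coro}
If $\dim A\geq2$, the graded automorphisms of $R^*(A)$ correspond bijectively to the pairs $(\sigma,u)$, where $\sigma\in\Aut(\C)$ and $u:\widehat A^\sigma\rightarrow\widehat A$ is a quasi-isogeny. In particular, if $A$ has a model over $\Q$ and ${\rm End}(A)=\Z$, they form a group isomorphic to $\Q^*\times\Aut(\C)$.
\end{coro}

\section{Two examples}\label{secexamples}

We first show that the isogeny in Theorem \ref{theoabelian} is not due to our use of rational coefficients.

\begin{prop}\label{propintegral}
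Two isogenous principally polarized abelian surfaces of Picard number $1$ have isomorphic graded Chow rings with integral coefficients.
\end{prop}

\begin{proof}
Such a surface $A$ is the Jacobian of a curve $\Theta$ of genus $2$, which we embed by sending a Weierstrass point to the origin. Then $\Theta^2=2\{0\}$ by adjunction. Multiplication by $\Theta$ induces an isomorphism $J_A\rightarrow{\rm Alb}(A)$. With integral coefficients, we thus have
$$\CH^1(A)=\Z\Theta\oplus J_A(\C),\qquad\CH^2(A)=\Z\{0\}\oplus\Theta\cdot J_A(\C)\oplus T_A,$$
where $T_A$ is the Albanese kernel. The group $T_A$ is divisible, and it is torsion free by \cite{roitman2}. The ring is therefore determined by the abstract group $J_A(\C)$ and the product $J_A(\C)\times J_A(\C)\rightarrow T_A$, which factors through $J_A(\C)_\Q$. An isogeny $B\rightarrow A$ induces isomorphisms $J_A(\C)_\Q\cong J_B(\C)_\Q$ and $T_A\cong T_B$ which are compatible with the products. The first one lifts to a group isomorphism $J_A(\C)\cong J_B(\C)$, because the torsion subgroups are direct summands isomorphic to $(\Q/\Z)^4$.
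\end{proof}

For instance, let $A$ be a principally polarized abelian surface with a model over $\Q$ and with ${\rm End}(A)=\Z$, and let $B$ be its quotient by a maximal isotropic subgroup of $A[2]$. Since $A$ has no endomorphism of degree $4$, the surface $B$ is not isomorphic to any conjugate of $A$, although it has the same integral Chow ring.

Finally, we return to the relation with a single square. The next statement shows that the bound $\dim A\geq4$ in \cite[Theorem 1.2]{voisinpirola} is optimal.

\begin{prop}
On a very general abelian threefold $A$, there is a nontorsion divisor $D\in\Pic^0(A)$ such that $D^2=0$ in $\CH^2(A)$.
\end{prop}

\begin{proof}
Up to isogeny, we can assume that $\Pic^0(A)=J_C$, where $C$ is a very general plane quartic. Let $o$ be a flex of $C$, and let $x_r\in J_C$ be the class of $r-o$. The pencil $|3o|$ defines a triple cover of $\mathbb P^1$ whose ramification divisor has degree $10$, so it has a ramification point $r\neq o$. We thus have $2r+s\in|3o|$ for some $s\in C$. It follows that $x_s=-2x_r$, and (\ref{eqsquares}) gives
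$$0=2x_r^2+x_s^2=6x_r^2.$$
If $x_r$ were a torsion point, there would be a morphism $C\rightarrow\mathbb P^1$ totally ramified over $0$ and $\infty$. By the Riemann--Hurwitz formula, it would have at most $6$ other branch points. The curves of genus $3$ with such a morphism form a countable union of families of dimension $\leq5$, while $\dim\mathcal M_3=6$. Hence $D:=x_r$ is not a torsion point.
\end{proof}

\end{document}
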